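# Almost all vertex-transitive graphs of fixed valency at least four are not Cayley graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ there are at least $\exp(c_d\,n/(\log n)^{12})$ connected $d$-valent vertex-transitive graphs of order at most $n$. The exponent is optimal up to a power of $\log n$. This disproves, in every valency $d\ge4$, two conjectures of Potočnik, Spiga and Verret: that the number of such graphs is $n^{O(d\log n)}$, and that almost all of them are Cayley graphs.

## 1. Introduction

The graphs we count are finite, simple and connected, and they are counted up to isomorphism. Let $VT_d(n)$ and $CAY_d(n)$ be the numbers of $d$-valent vertex-transitive graphs and $d$-valent Cayley graphs of order at most $n$.

Potočnik, Spiga and Verret [PSV, Theorems 1.1 and 1.2] proved that, as $n\to\infty$,
$$CAY_d(n)=n^{\Theta(d\log n)}\quad(d\ge3),\qquad VT_3(n)=n^{\Theta(\log n)}.\tag{1}$$
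Conder and Potočnik [CP] proved that each of the 22 types of cubic edge-transitive graphs also has growth $n^{\Theta(\log n)}$. The following were conjectured in [PSV] for all $d\ge3$.

* **(A)** $VT_d(n)\le n^{bd\log n}$ for an absolute constant $b$. This is the upper bound in their Conjecture 1.3.
* **(B)** $CAY_d(n)/VT_d(n)\to1$ as $n\to\infty$. This is their Conjecture 1.5.

Statement (B) is the fixed-valency form of the McKay–Praeger conjecture. The form with unrestricted valency was recently proved by Su and Xia [SX]. For $d\ge4$, the best previous lower bound on $VT_d(n)$ that I know of is the one supplied by Cayley graphs in (1).

**Theorem 1.** *For every $d\ge4$ there is $c_d>0$ such that, for all large $n$,*
$$VT_d(n)\ \ge\ \exp\!\Big(\frac{c_d\,n}{(\log n)^{12}}\Big).$$

Counting all labelled $d$-regular graphs gives $VT_d(n)\le n^{dn+1}$. Thus $VT_d(n)=\exp(n^{1+o(1)})$ for every $d\ge4$. By (1), the hypothesis $d\ge4$ is necessary.

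**Corollary 2.** *Let $d\ge4$.*

1. *Statements (A) and (B) are false. In fact $CAY_d(n)/VT_d(n)\to0$.*
2. *For almost all $d$-valent vertex-transitive graphs of order at most $n$, every vertex-transitive group of automorphisms has order greater than $\exp(\sqrt n/(\log n)^7)$.*

Statement (B) for $d=3$ is not decided here.

**Method and credit.** Our argument resembles the enumeration scheme of [CP], which also appears in [PSV]. There one parametrises the covers along which a group lifts by invariant objects in a module over a finite field. A rigidity argument then shows that few of these covers are isomorphic.

We work with *branched* covers, in which some edges lift to 4-cycles. These are parity gadgets in the style of Cai, Fürer and Immerman [CFI]. De la Salle and Tessera [ST] used cohomological twisting to construct many infinite vertex-transitive graphs. Xia and Zheng [XZ] used the large middle layers of modular group algebras to count minimally transitive groups.

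The proof has two parts. Sections 2 and 3 construct one finitely presented module whose reductions over certain finite groups $H$ have at least $c|H|/(\log|H|)^{12}$ independent invariant vectors. Sections 4 and 5 turn such vectors into 4-valent vertex-transitive graphs of order $O(|H|)$.

**Notation.** We write $\mathbb F=\mathbb F_2$. Modules are left modules. For a group $N$ acting on a module $M$, the space of invariants is $M^N$, and $M_N$ is the largest quotient on which $N$ acts trivially.

## 2. A module with many invariants

Let $L=C_2\wr\mathbb Z$. It is generated by commuting involutions $\alpha_i$ ($i\in\mathbb Z$) and an element $\sigma$ with $\sigma\alpha_i\sigma^{-1}=\alpha_{i+1}$. Let $L_k$ be the kernel of the natural map $L\to C_2\wr C_k$. This is the normal closure of $\sigma^k$.

Let $\langle\lambda\rangle$ be infinite cyclic, and put
$$R=\mathbb F[L\times\langle\lambda\rangle],\qquad z=1+\lambda,\qquad y_i=\lambda+\alpha_i,\qquad M=R/R(z+y_0\sigma).$$

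**Lemma 3.** *Let $k=3\ell$, let $m\ge k+2$ be a power of two, and let $\overline M=M_{L_k\times\langle\lambda^m\rangle}$. The space of $(L\times\langle\lambda\rangle)$-invariants in $\overline M$ has dimension at least $8^\ell/(48\ell^7)$.*

*Proof.* Work in the group algebra of $(C_2\wr C_k)\times C_m$. Here $z^m=0$ and $y_i^2=z^2$. For $S\subseteq\mathbb Z/k$ put $y_S=\prod_{i\in S}y_i$. The monomials $z^cy_S\sigma^i$ with $0\le c<m$ and $i\in\mathbb Z/k$ form a basis. The module $\overline M$ is the quotient by the span of the elements
$$z^cy_S\sigma^i(z+y_0\sigma)=z^{c+1}y_S\sigma^i+\begin{cases}z^c\,y_{S\cup\{i\}}\,\sigma^{i+1}&(i\notin S),\\ z^{c+2}\,y_{S\setminus\{i\}}\,\sigma^{i+1}&(i\in S).\end{cases}\tag{2}$$

Give $z^cy_S\sigma^i$ the *degree* $c+|S|$ and the *label* $(S,i)$. By a *track* we mean an orbit of the permutation
$$(S,i)\mapsto(S\mathbin\triangle\{i\},\,i+1).$$
Each track has length $2k$. The two terms in (2) have the same degree, and their labels are consecutive on a track.

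*Independent vectors.* For a track $\mathcal O$, consider the $2k$ monomials with label in $\mathcal O$ and degree
$$m-1+\min_{(S,i)\in\mathcal O}|S|.$$
Their exponents $c$ lie between $m-1-k\ge1$ and $m-1$. So they are basis elements, and by (2) they have a common image $q_{\mathcal O}\in\overline M$.

Each element (2) involves either two of these monomials or none. The sum of their coefficients is therefore a well-defined functional on $\overline M$. It equals $1$ on $q_{\mathcal O}$ and $0$ on every other $q_{\mathcal O'}$. Hence the $q_{\mathcal O}$ are linearly independent.

*Invariant vectors.* Call a track *good* if its sets of minimum size cover $\mathbb Z/k$. If $(S,i)\in\mathcal O$ has $|S|$ minimal, then $z^{m-1}y_S\sigma^i$ represents $q_{\mathcal O}$. Thus $q_{\mathcal O}$ is annihilated by $z$, and by $y_j$ for every $j\in S$.

If $\mathcal O$ is good, it follows that $\lambda$ and all the $\alpha_j$ fix $q_{\mathcal O}$. The element $\sigma$ permutes the vectors belonging to good tracks, in orbits of size at most $k$. The orbit sums are independent invariants.

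*Counting good tracks.* A *bridge of height $h$* is a sequence in $\{\pm1\}^\ell$ whose sum is $h$ and whose partial sums all lie in $[0,h]$.

Extend any $\varepsilon\in\{\pm1\}^\ell$ by the rule $\varepsilon_{i+\ell}=-\varepsilon_i$. Its partial sums satisfy $p_{i+\ell}=p_\ell-p_i$. So a minimum of the partial sums is followed, $\ell$ steps later, by a maximum. One of the $2\ell$ shifts of $\varepsilon$ is therefore a bridge. Hence there are at least $2^\ell/(2\ell)$ bridges, and at least $2^\ell/(2\ell^2)$ of them have a common height $h$.

Choose bridges $\beta_1,\beta_2,\beta_3$ of this height. Index the sequence $(\beta_1,-\beta_2,\beta_3)$ by $0,\dots,k-1$. Let $I_1,I_2,I_3$ be its three blocks of positions, and let $S$ be the set of positions of the entries $-1$. Along the track of $(S,0)$, the successive changes in the size of the set are
$$\beta_1,\ -\beta_2,\ \beta_3,\ -\beta_1,\ \beta_2,\ -\beta_3.$$
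The size is minimal at times $0$, $2\ell$ and $4\ell$. The sets at these times are
$$S,\qquad S\mathbin\triangle(I_1\cup I_2),\qquad S\mathbin\triangle(I_2\cup I_3).$$
They cover $\mathbb Z/k$, so the track is good.

Each track contains exactly two labels of the form $(S,0)$. The number of independent invariants is therefore at least
$$\frac1{2k}\Big(\frac{2^\ell}{2\ell^2}\Big)^3=\frac{8^\ell}{48\ell^7}.\qquad\square$$

## 3. Passing to generators of orders three and two

**Proposition 4.** *There are a group $G=\langle t,a\rangle$ with $t^3=a^2=1$, a finitely presented $\mathbb F[G]$-module $Q$, and finite quotients $H_\ell=G/N_\ell$, indexed by the positive multiples $\ell$ of $16$, with the following properties.*

1. *$G$ contains $\mathbb Z^2$. The elements $t,a$ have orders $3,2$ in every $H_\ell$.*
2. *$N_\ell\le N_{\ell'}$ whenever $\ell'\mid\ell$. Every finite subset of $G$ injects into $H_\ell$ for all large $\ell$.*
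3. *$|H_\ell|=\Theta(\ell^58^\ell)$.*
4. *$\dim(Q_{N_\ell})^{H_\ell}\ge8^\ell/(48\ell^7)$.*

*Proof.* Let $L^*=L\rtimes\langle r_1\rangle$, where the involution $r_1$ inverts $\sigma$ and sends $\alpha_i$ to $\alpha_{-i}$. Put $r_0=\alpha_0$ and $r_2=\sigma r_1$. The involutions $r_0,r_1,r_2$ generate $L^*$, and
$$(r_0r_1)^2=(r_2r_0)^4=1,\qquad r_1r_2=\sigma^{-1}.$$

Let $\omega=e^{2\pi i/3}$. Let $W$ be the group of maps $x\mapsto\pm\omega^jx+v$ with $v\in\mathbb Z[\omega]$. We denote a translation by its vector. In $\Gamma=(L^*\wr C_3)\times W$ define
$$t=(\text{cyclic shift},\ x\mapsto\omega x),\qquad a=((r_0,r_1,r_2),\ x\mapsto1-x),$$
and let $G=\langle t,a\rangle$.

We first show that $G$ has finite index in $\Gamma$. The other two $\langle t\rangle$-conjugates of $a$ are
$$a'=((r_1,r_2,r_0),\ x\mapsto\omega'-x),\qquad a''=((r_2,r_0,r_1),\ x\mapsto\omega''-x),$$
where $\{\omega',\omega''\}=\{\omega,\omega^2\}$. With $v=4(1-\omega')$ we have
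$$u:=(aa')^4=((1,\sigma^{-4},1),\,v),\qquad u^{-1}a''ua''=((1,\alpha_4\alpha_0,1),\,-2v).$$
Squaring the second element gives $(1,-4v)\in G$. Multiplying this by $u^4$ gives $((1,\sigma^{-16},1),0)\in G$.

The group $\langle a,a',a''\rangle$ projects onto $L^*$ in the middle coordinate, so $G$ contains $L_{16}$ in that coordinate. Conjugating by $t$, and using $4v\,\mathbb Z[\omega]\supseteq48\,\mathbb Z[\omega]$, we obtain
$$G\ \ge\ L_{16}^3\times48\,\mathbb Z[\omega].$$
This subgroup has finite index in $\Gamma$.

For $16\mid\ell$, let $m$ be the least power of two with $m\ge3\ell+2$, and put
$$N_\ell=L_\ell^3\times3m\,\mathbb Z[\omega].$$
This subgroup is contained in $G$ and is normal in $\Gamma$. Its index in $\Gamma$ is $3(2\ell\,2^\ell)^3\cdot54m^2$. Properties 1–3 follow.

Let $\Delta\le\Gamma$ be generated by the $\alpha_i$ in all three coordinates, the element $(\sigma,\sigma,\sigma)$, and the translation by $3$. Send the copy of $\alpha_i$ in coordinate $j\in\{0,1,2\}$ to $\alpha_{3i+j}$. Send the last two generators to $\sigma^3$ and $\lambda$. This identifies $\Delta$ with a subgroup of index $3$ in $L\times\langle\lambda\rangle$, and identifies $\Delta\cap N_\ell$ with $L_{3\ell}\times\langle\lambda^m\rangle$.

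Let $Q$ be the restriction to $G$ of $\mathbb F[\Gamma]\otimes_{\mathbb F[\Delta]}M$. Induction preserves finite presentation, and so does restriction to a subgroup of finite index. Thus $Q$ is finitely presented.

The $\Gamma/N_\ell$-module $Q_{N_\ell}$ is induced from the $\Delta/(\Delta\cap N_\ell)$-module $\overline M$ of Lemma 3. Its $\Gamma$-invariants therefore have dimension $\dim\overline M^{\Delta}$. This proves property 4. $\square$

We next put the module into a form suited to the graph construction. Let $H=H_\ell$, and identify $\mathbb F[H]$ with the space of functions $H\to\mathbb F$. Put
$$P_H=\{b\in\mathbb F[H]:\ b(h)+b(ht)+b(ht^2)=0\text{ for all }h\}=\mathbb F[H](1+t^{-1}).$$

Let $E=\mathbb F[G]^s$, with basis $e_1,\dots,e_s$, and let $\varphi=(1+t)e_1$. For $\mu\in\mathbb F[H]^s$, $h\in H$ and $u\in E$, write $\langle\mu,hu\rangle$ for the standard scalar product of $\mu$ with the element $hu$ of $\mathbb F[H]^s$. Thus $\langle\mu,he_i\rangle=\mu_i(h)$.

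A *system* is an integer $s\ge 1$ together with a finite set $\Psi\subset E$. It defines a submodule of $P_H$:
$$B_H(\Psi)=\big\{\,h\mapsto\langle\mu,h\varphi\rangle\ :\ \mu\in\mathbb F[H]^s,\ \ \langle\mu,h\psi\rangle=0\text{ for all }h\in H,\ \psi\in\Psi\,\big\}.$$
Put $\nu_H(\Psi)=\dim\,(P_H/B_H(\Psi))^H$.

**Lemma 5.** *There are a constant $c>0$ and a finite list of systems such that, for every large multiple $\ell$ of $16$, some $\Psi$ in the list satisfies $\nu_{H_\ell}(\Psi)\ge c\,8^\ell/\ell^7$.*

*Proof.* Present $Q$ as the quotient of $\mathbb F[G]^r$ by finitely many relators $\rho_k$. Let $v_1,\dots,v_{2r}$ be the standard basis vectors of $\mathbb F[G]^r$ and their multiples by $a$. Write $H=H_\ell$. For $0\le j\le2r$, let $Q_j$ be the image of $\sum_{i\le j}P_Hv_i$ in $Q_{N_\ell}$.

The quotient $\mathbb F[H]/(P_H+P_Ha)$ is the permutation module on $H/\langle t,ata\rangle$. It has dimension at most $2$. So $Q_{2r}$ has codimension at most $2r$, and
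$$\dim(Q_{N_\ell})^H\le2r+\sum_{j=1}^{2r}\dim(Q_j/Q_{j-1})^H.$$

The map $b\mapsto bv_j$ sends $P_H$ onto $Q_j/Q_{j-1}$. Its kernel consists of the elements $\mu_j(1+t^{-1})$ arising from solutions, with $\mu_i,\mu_k'\in\mathbb F[H]$, of
$$\sum_{i\le j}\mu_i(1+t^{-1})v_i+\sum_k\mu_k'\rho_k=0.$$
Right multiplication satisfies $(\mu_i g)(h)=\mu_i(hg^{-1})$. Hence each coordinate of this equation says that $\langle\mu,h\psi\rangle=0$ for all $h$, where $\mu$ is the tuple of unknowns and $\psi$ does not depend on $\ell$.

If we list $\mu_j$ first, the kernel is $B_H(\Psi_j)$ for a system $\Psi_j$ independent of $\ell$. The lemma now follows from Proposition 4(4). $\square$

The next two sections prove the following.

**Proposition 6.** *For every system $\Psi$ there are $\ell_0$ and $C$ such that, whenever $\ell_0\mid\ell$ and $H=H_\ell$,*
$$VT_4(C|H|)\ge2^{\nu_H(\Psi)-1}.$$

## 4. Encoding a system in a bounded extension of $H$

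Fix a system $\Psi$. Replacing $\Psi$ by the $\mathbb F$-span of $\Psi\cup a\Psi$ does not change $B_H(\Psi)$. So we assume that $\Psi$ is a finite $a$-invariant subspace of $E$.

The first lemma presents the free module $E$ by three-term relations.

**Lemma 7.** *There are $\ell_0$, a finite $\mathbb F[H_{\ell_0}]$-module $T$, a finite $a$-invariant subspace $U\subset E$ containing $\Psi$, and an $a$-equivariant linear surjection $\pi:T\to U$ such that:*

1. *$\ker\pi$ generates $T$ as a $G$-module;*
2. *$\pi(\kappa)=\varphi$ for some $\kappa\in T$ fixed by $t$;*
3. *the sequence*
$$\mathbb F[G]\otimes_{\langle t\rangle}T\xrightarrow{\ \partial\ }\mathbb F[G]\otimes_{\langle a\rangle}U\longrightarrow E\longrightarrow0\tag{3}$$
*is exact, where $\partial(g\otimes\tau)=\sum_{j=0}^2gt^j\otimes\pi(t^{-j}\tau)$ and the second map is $g\otimes u\mapsto gu$.*

*Proof.* By taking direct sums, we may assume $s=1$.

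Let $Y$ be the infinite connected cubic graph whose half-edges are the elements $g\in G$, whose vertices are the cosets $g\langle t\rangle$, and whose edges are the cosets $g\langle a\rangle$. If $Y$ were a tree, then $G$ would be $C_3*C_2$, which does not contain $\mathbb Z^2$. So $Y$ has a cycle. By symmetry, any two edges at a vertex lie on a common cycle. We identify a cycle $\gamma$ with the indicator function of its set of half-edges.

Choose a finite family $\mathcal C$ of cycles with connected union $\Sigma$, including a cycle $\gamma_0$ through the half-edges $1$ and $t^{-1}$. Choose it large enough that
$$X=\{x\in G:\ x^{-1}\text{ is a half-edge of }\Sigma\}$$
contains the support of every element of $\Psi$. Then $aX=X$. Let $U$ be the span of $X$.

Choose $\ell_0$ so that the map $x\mapsto\bar x$ from $G$ to $H_{\ell_0}$ is injective on $\langle t\rangle X$, and so that $|H_{\ell_0}|>\max(|X|,6)$. Let $T$ be the free $\mathbb F[H_{\ell_0}]$-module on symbols $\tau_\gamma$ for $\gamma\in\mathcal C$. For $y\in H_{\ell_0}$ define
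$$\pi(y\tau_\gamma)=\sum_{x\in G,\ \bar x=y}\gamma(x^{-1})\,x.$$
At most one term is nonzero. The map $\pi$ is onto $U$. It is $a$-equivariant because $\gamma(ga)=\gamma(g)$.

If $y\notin\bar X$, then $y\tau_\gamma\in\ker\pi$ for all $\gamma$. This proves 1. For 2, take $\kappa=(1+t+t^2)\tau_{\gamma_0}$.

The middle module in (3) is free. It has one basis element for each edge of $\Sigma$, namely
$$\delta(x^{-1}\langle a\rangle)=x^{-1}\otimes x\qquad(x\in X).$$
All these basis elements map to $1\in E$. So the second map is onto, and its kernel is generated by the sums $\delta(\eta)+\delta(\eta')$ over pairs of edges of $\Sigma$. On the other hand,
$$\partial(1\otimes y\tau_\gamma)=\sum_{\bar x=y}x\sum_{j=0}^2\gamma(x^{-1}t^j)\,\delta(x^{-1}t^j\langle a\rangle).$$
Only elements $x\in\langle t\rangle X$ can contribute, so at most one does. Thus the image of $\partial$ is generated by the sums $\delta(\eta)+\delta(\eta')$ with $\eta,\eta'$ consecutive on a cycle of $\mathcal C$.

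Two cycles of a cubic graph that share a vertex also share an edge. Since $\Sigma$ is connected, these sums generate the whole kernel. $\square$

Put $K=\pi^{-1}(\Psi)$, an $a$-invariant subspace of $T$. To keep the valency at four, we must recover both $K$ and $a$ from just two generators. The device is a variant of the wreath product embedding of Neumann and Neumann [NN].

**Lemma 8.** *There are an integer $q$, an element $\theta\in\mathrm{Alt}(q)$ of order prime to $42$, an involution $\iota\in\mathrm{Alt}(q)$, and a vector $f\in K^q$ with the following property. In $K^q\rtimes(\langle a\rangle\times\mathrm{Alt}(q))$, where $a$ acts diagonally, the element $\hat a=fa\iota$ is an involution, and $\langle\theta,\hat a\rangle$ contains $a$ and the diagonal copy of $K$.*

*Proof.* Take a prime $p\ge4|K|+10$ and put $q=p+5$. Partition $\{1,\dots,q\}$ into sets $I,J$ of sizes $p,5$. Let $\theta=\theta_I\theta_J$ be a product of full cycles on $I$ and $J$.

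Let $\iota$ be a product of $2|K|+2$ disjoint transpositions. One of them exchanges a point $i_0\in I$ with a point of $J$, and the others lie in $I\setminus\{i_0\}$. Allot two of the latter to each $c\in K$. For each transposition $(i\ i')$ allotted to $c$, set $f_i=c$ and $f_{i'}=ac$. Set all other coordinates of $f$ to zero. Then $\sum_if_i=0$. Also $a\iota$ fixes $f$, so $\hat a$ is an involution.

The group $D=\langle\theta,\hat a\rangle$ contains $\theta_I$ and $\theta_J$. Since $f$ vanishes on $J\cup\{i_0\}$, it also contains $\hat a\theta_J\hat a=\iota\theta_J\iota$. These three cycles generate a transitive group. That group contains a $p$-cycle with $p>q/2$, so it is primitive. By Jordan's theorem, a primitive group of degree $q$ containing a cycle of prime length at most $q-3$ contains $\mathrm{Alt}(q)$ [DM, Theorem 3.3E]. Thus $\mathrm{Alt}(q)\le D$, and hence $fa\in D$.

The commutator of $fa$ with $\rho\in\mathrm{Alt}(q)$ is $f+\rho f$. Take $\rho$ to be a 3-cycle on two points of $J$ and a point $i\in I$ with $f_i=c$. We obtain a vector with $c$ in two coordinates and zero elsewhere. Conjugating by $\mathrm{Alt}(q)$ shows that $D$ contains every vector in $K^q$ with coordinate sum zero.

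These vectors include the diagonal, since $q$ is even. They also include $f$, so $a\in D$. $\square$

Now let $H=H_\ell$ with $\ell_0\mid\ell$. Let $\zeta$ have order $7$, and put
$$\widehat\Omega=\big(T^q\rtimes(H\times\mathrm{Alt}(q))\big)\times\langle\zeta\rangle,$$
with $H$ acting diagonally. For $\tau\in T$ write $[\tau]=(\tau,\dots,\tau)$, so that $h[\tau]h^{-1}=[h\tau]$. Define
$$\hat t=t\,[\kappa]\,\theta\,\zeta,\qquad\hat a=fa\iota,\qquad\Omega=\langle\hat t,\hat a\rangle.$$

The four factors of $\hat t$ commute and have pairwise coprime orders. Each of them is therefore a power of $\hat t$. By Lemma 8, $\Omega$ contains $a$ and $[K]$. Hence it contains $H$, and by Lemma 7(1) it contains $[T]$. Finally,
$$|\Omega|\le7\,q!\,|T|^q\,|H|,\tag{4}$$
where $q$ and $T$ do not depend on $\ell$.

## 5. The graphs

We regard functions on $H$ as functions on $\Omega$ through the projection $\Omega\to H$. Let
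$$Z=\{w\in\mathbb F^{\mathbb Z/3}:\ w_0+w_1+w_2=0\}.$$
Two distinct elements of $Z$ agree in exactly one coordinate, and the index of that coordinate determines their difference.

For $b\in P_H$, define a graph $X_b$ on the vertex set $\Omega\times Z$ with two kinds of edges.

* A **red** edge is directed from $(g,w)$ to $(g\hat t,w')$, where $w'_j=w_{j+1}+b(gt^{j+1})$ for all $j$.
* A **blue** edge joins $(g,w)$ and $(g\hat a,w')$ whenever $w_0=w'_0$.

Each vertex has one red successor, one red predecessor and two blue neighbours. The elements $1,\hat t,\hat t^{-1},\hat a$ are distinct, so $X_b$ is simple and 4-valent. Colours and directions only aid the description: isomorphisms are not assumed to preserve them.

We call $\{g\}\times Z$ the *fibre* over $g$. By induction, $k$ forward red steps lead from $(g,w)$ to
$$(g\hat t^k,\,w^{(k)}),\qquad w^{(k)}_j=w_{j+k}+k\,b(gt^{j+k}).\tag{5}$$

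Let $\xi:\Omega\to Z$. The map $(g,w)\mapsto(g,w+\xi(g))$ is an isomorphism $X_b\to X_{b+\beta}$ if and only if
$$\xi_j(g\hat t)=\xi_{j+1}(g)+\beta(gt^{j+1}),\qquad\xi_0(g\hat a)=\xi_0(g)\tag{6}$$
for all $g$ and $j$.

**Lemma 9.** *For $\beta\in P_H$, the equations (6) have a solution $\xi:\Omega\to Z$ if and only if $\beta\in B_H(\Psi)$.*

*Proof.* **Sufficiency.** Suppose $\beta(h)=\langle\mu,h\varphi\rangle$, where $\langle\mu,h\psi\rangle=0$ for all $h\in H$ and $\psi\in\Psi$. Write $g\in\widehat\Omega$ as $g=(\tau_1,\dots,\tau_q)\,h\rho\zeta^i$, with $h\in H$ and $\rho\in\mathrm{Alt}(q)$. Set
$$F(g)=\langle\mu,\ h\,\pi(h^{-1}\tau_1)\rangle.$$

The function $F$ is invariant under right multiplication by $\mathrm{Alt}(q)$ and by $\zeta$. It is right-invariant under $a$ because $\pi$ is $a$-equivariant. For $c\in T^q$ we have
$$F(gc)=F(g)+\langle\mu,\ h\,\pi(c_{\rho^{-1}(1)})\rangle.$$
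In particular $F(gf)=F(g)$ and $F(g[\kappa])=F(g)+\beta(g)$.

The two maps in (3) compose to zero, so $F(g)+F(gt)+F(gt^2)=0$. Thus $\xi_j(g)=F(gt^j)$ defines a map $\Omega\to Z$. It satisfies (6), since $\hat t\,t^j=t^{j+1}[\kappa]\theta\zeta$ and $\hat a=fa\iota$.

**Necessity.** Let $\xi$ solve (6), and put $F=\xi_0$. As in (5),
$$\xi_j(g\hat t^k)=\xi_{j+k}(g)+k\,\beta(gt^{j+k}).$$
Choose $k$ so that $\hat t^k$ equals $t$, $[\kappa]$ and $\theta$ in turn. These exponents are congruent modulo $6$ to $4$, $3$ and $0$. The first choice gives $\xi_j(g)=F(gt^j)$. With the second we obtain
$$F(g)+F(gt)+F(gt^2)=0,\qquad F(g[\kappa])=F(g)+\beta(g).\tag{7}$$
The third shows that $F$ is right-invariant under $\theta$. It is also right-invariant under $\hat a$. By Lemma 8 it is right-invariant under $a$ and $[K]$.

We need $\mu$ with $\langle\mu,h\varphi\rangle=\beta(h)$ and $\langle\mu,h\psi\rangle=0$ for all $h\in H$ and $\psi\in\Psi$. By linear algebra, it suffices to show that every relation
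$$\sum_{h\in H}h(c_h\varphi+\psi_h)=0\quad\text{in }\mathbb F[H]^s\qquad(c_h\in\mathbb F,\ \psi_h\in\Psi)$$
implies $\sum_hc_h\beta(h)=0$.

The sequence (3) remains exact after applying $\mathbb F[H]\otimes_{\mathbb F[G]}-$. So, given such a relation, there are elements $\tau_h\in T$ with $\tau_{ht}=t^{-1}\tau_h$ and
$$\sum_hh\otimes(c_h\varphi+\psi_h)=\sum_hh\otimes\pi(\tau_h)\quad\text{in }\mathbb F[H]\otimes_{\langle a\rangle}U.$$
Put $\tau'_h=\tau_h+c_h\kappa$. Comparing components at the coset $\{h,ha\}$ gives
$$\pi(\tau'_h+a\tau'_{ha})=\psi_h+a\psi_{ha}\in\Psi.$$
Thus $\tau'_h+a\tau'_{ha}\in K$, and so $ha[\tau'_{ha}]\in h[\tau'_h][K]a$. The terms for $h$ and $ha$ therefore cancel in the sum
$$\sum_hF(h[\tau'_h])=0.$$
Also $ht[\tau_{ht}]=h[\tau_h]t$. Summing the first equation of (7) over the cosets of $\langle t\rangle$ in $H$ gives
$$\sum_hF(h[\tau_h])=0.$$
By the second equation of (7), the last two sums differ by $\sum_hc_h\beta(h)$. This quantity is therefore zero. $\square$

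Call $b\in P_H$ *admissible* if its class in $P_H/B_H(\Psi)$ is $H$-invariant.

**Lemma 10.** *Every $X_b$ is connected. If $b$ is admissible, then $X_b$ is vertex-transitive, and every left translation of $\Omega$ is induced by an automorphism of $X_b$ that permutes the fibres.*

*Proof.* Take two vertices in one fibre that agree in coordinate $j\in\{0,1,2\}$. By (5), after $j$ red steps they agree in coordinate $0$, and then they have a common blue neighbour. So each fibre lies in one component. Since $\hat t$ and $\hat a$ generate $\Omega$, the graph is connected.

Let $g_0\in\Omega$ have image $h_0\in H$. The map $(g,w)\mapsto(g_0g,w)$ is an isomorphism $X_b\to X_{h_0b}$. If $b$ is admissible, Lemma 9 gives an isomorphism $X_{h_0b}\to X_b$ that preserves every fibre. The composite induces left translation by $g_0$.

It remains to prove transitivity on one fibre. Consider the functions $\gamma:H\to\mathbb F$ satisfying
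$$\gamma(ha)=\gamma(h),\qquad\gamma(h)+\gamma(ht)+\gamma(ht^2)=0.$$
They form a space of dimension at least $|H|/2-|H|/3>0$, invariant under left translation. Each gives a solution $\xi_j(g)=\gamma(gt^j)$ of (6) with $\beta=0$, and hence an automorphism of $X_b$.

After translating $\gamma$, we may assume $\xi(1)\ne0$. Translating further by powers of $t$ rotates the coordinates of $\xi(1)$, and so gives all three nonzero vectors of $Z$. $\square$

**Lemma 11.** *An isomorphism class of graphs contains graphs $X_b$ from at most two invariant classes $b+B_H(\Psi)$.*

*Proof.* Let $b,b'$ be admissible, and let $\Phi:X_b\to X_{b'}$ be an isomorphism.

*Colours are preserved.* Every blue edge lies on a 4-cycle. We claim that no red edge does.

A 4-cycle gives a word of length four in $\hat t^{\pm1},\hat a$ that equals $1$. The letters $\hat t$ and $\hat t^{-1}$ are never cyclically adjacent in this word, since that would retrace an edge. Projecting to $\langle\zeta\rangle$ shows that they occur equally often. So if they occur at all, the word is a cyclic shift of $\hat t\hat a\hat t^{-1}\hat a$. Then $t$ and $a$ commute in $H$, contradicting $|H|>6$.

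*Directions are all preserved or all reversed.* The map $\Phi$ sends each red cycle to a red cycle. Put $\epsilon(v)=1$ if it preserves the direction of the red cycle through $v$, and $\epsilon(v)=-1$ otherwise.

Choose $k>0$ with $\hat t^k=\zeta$. Then $6\mid k$. By (5), $k$ red steps lead from $v=(g,w)$ to $v\zeta:=(g\zeta,w)$. Hence
$$\Phi(v\zeta)=\Phi(v)\zeta^{\epsilon(v)}.$$
If $vv'$ is a blue edge, then $v\zeta$ and $v'\zeta$ are also joined by a blue edge. Suppose $\Phi(v)$ lies over $g'$. Then $\Phi(v')$ lies over $g'\hat a$, and we obtain
$$g'\zeta^{\epsilon(v)}\hat a=g'\hat a\,\zeta^{\epsilon(v')}.$$
So $\epsilon(v)=\epsilon(v')$. By connectedness, $\epsilon$ is constant. Call its value the *sign* of $\Phi$.

*Sign $+1$ forces equal classes.* Suppose the sign is $+1$. If $v$ lies over $g$ and $\Phi(v)$ lies over $g'$, then $g'g^{-1}$ does not change as $v$ moves along an edge. So $\Phi$ induces a left translation of $\Omega$. By Lemma 10 we may assume that $\Phi$ preserves every fibre.

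Two vertices of a fibre agree in coordinate $j$ exactly when, after $j$ red steps, they have the same blue neighbours. This property is preserved by $\Phi$. Hence $\Phi$ preserves differences within each fibre, and it has the form $(g,w)\mapsto(g,w+\xi(g))$. Lemma 9 gives $b+b'\in B_H(\Psi)$.

Signs multiply under composition. So among any three isomorphic graphs $X_b$, two are related by an isomorphism of sign $+1$. $\square$

There are $2^{\nu_H(\Psi)}$ invariant classes, and each $X_b$ has $4|\Omega|$ vertices. Lemmas 10 and 11, together with (4), prove Proposition 6.

## 6. Proofs of the main results

*Proof of Theorem 1.* Apply Proposition 6 to each of the finitely many systems in Lemma 5. Let $\ell_1$ be a common multiple of the resulting integers $\ell_0$. By Proposition 4(3), there are $C_1\ge1$ and $c_1>0$ such that
$$VT_4(C_1\ell^58^\ell)\ge\exp(c_18^\ell/\ell^7)$$
for all large multiples $\ell$ of $\ell_1$.

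Given a large $n$, take the largest such $\ell$ with $C_1\ell^58^\ell\le n$. Consecutive values of $\ell^58^\ell$ have bounded ratio, so $\ell^58^\ell\ge c_2n$ for a constant $c_2>0$. Also $\ell\le\log n$. Thus
$$\frac{8^\ell}{\ell^7}\ge\frac{c_2\,n}{(\log n)^{12}},$$
which proves the case $d=4$.

For $d>4$, take Cartesian products with the complete graph $K_{d-3}$. The product of a connected 4-valent vertex-transitive graph with $K_{d-3}$ is connected, $d$-valent and vertex-transitive. Finite connected graphs factor uniquely into primes under the Cartesian product [S], so non-isomorphic graphs give non-isomorphic products. Hence $VT_d(n)\ge VT_4(n/(d-3))$. $\square$

*Proof of Corollary 2.* Part 1 follows from Theorem 1 and (1).

For part 2, put $N=\exp(\sqrt n/(\log n)^7)$. Suppose a connected $d$-valent graph has a vertex-transitive group of order at most $N$. Choose $d$ elements of that group taking a fixed vertex to its $d$ neighbours. They generate a vertex-transitive subgroup $A$.

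By Lubotzky's theorem [L, Theorem 1], there are at most $N^{O(d\log N)}$ isomorphism types of $d$-generated groups of order at most $N$. Given $A$, there are at most $N^{\log_2N}$ choices for the stabiliser of the fixed vertex. There are then at most $N^d$ choices for its neighbours, and these data determine the graph.

The number of such graphs is therefore $\exp(O_d(n/(\log n)^{14}))$. By Theorem 1, this is $o(VT_d(n))$. $\square$
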